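\documentclass[a4paper,12pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bZ}{\mathbb Z}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bP}{\mathbb P}
\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}
\newcommand{\kb}{\bar{k}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\dv}{\operatorname{div}}

\title{On Inseparable Forms of the Affine Plane\\ and\\ a Question of Russell}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a form of the affine plane over an arbitrary field is trivial if it is separably
dominated by an affine space. Over every imperfect field, we construct a non-trivial form which is
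inseparably dominated by the plane and a non-trivial form which is rational. These results settle
a question of P.~Russell in dimension two.
\end{abstract}

\smallskip
\noindent
{\small {\bf Keywords}. Affine Plane, Purely Inseparable Form, Imperfect Field,
Minimal Model Program, Associated Graded Ring.}

\section{Introduction}

Let $k$ be a field and $\kb$ its algebraic closure. We write $k^{[n]}$ for a polynomial ring in $n$
variables over $k$. A $k$-algebra $A$ is a {\it form} of $k^{[n]}$ if
$A\otimes_k\kb\cong\kb^{[n]}$. The form is {\it trivial} if $A\cong k^{[n]}$, and {\it purely
inseparable} if it becomes trivial over the perfect closure of $k$. A subalgebra $A$ of $k^{[n]}$ is
{\it separably} (resp.\ {\it birationally}) {\it contained} in $k^{[n]}$ if the extension of the
fields of fractions is separable (resp.\ trivial).

In the Montreal problem list of 1994 (\cite{P}), P.~Russell asked:

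\smallskip
\noindent
{\bf Question 1}: Let $A$ be a purely inseparable form of $k^{[n]}$.
\begin{enumerate}
\item[(a)] Is $A$ trivial if its field of fractions is purely transcendental over $k$?
\item[(b)] Is $A$ trivial if it is birationally contained in $k^{[n]}$?
\end{enumerate}

The case $n=1$ is elementary, and the forms of $k^{[1]}$ have been studied in detail (see
\cite{R1}, \cite{KMT}). T.~Kambayashi (\cite{Ka}) showed that $k^{[2]}$ has no non-trivial separable
forms, but every imperfect field carries non-trivial purely inseparable ones. Part (a) is known to
fail for certain pairs $(n,p)$, where $p={\rm ch.}\,k$. For instance, the unipotent group
$R_{k'/k}\mathbb G_m/\mathbb G_m$, with $k'/k$ purely inseparable of degree $p$, gives a non-trivial
rational form of $k^{[p-1]}$ (cf.\ \cite{O}). For $n=2$, such examples cover only $p=2,3$.

Part (b) came from the study of birational subrings of $k^{[2]}$ by S.M.~Bhatwadekar and Russell
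(\cite{BR}). It is tied to the characterization of the plane due to T.~Fujita, M.~Miyanishi, T.~Sugie
and Russell (\cite{F}, \cite{MS}, \cite{R2}): over a {\it perfect} field, a smooth, geometrically
factorial affine domain of dimension two which is separably contained in a polynomial ring is
$k^{[2]}$. For arbitrary fields, Bhatwadekar and N.~Gupta (\cite{BG}) obtained the best known
consequence of this characterization, the cancellation property of $k^{[2]}$.

In this paper, we prove that over any field, a form of $k^{[2]}$ which is separably contained in a
polynomial ring is trivial (Theorem \ref{main}). This answers Question 1(b) affirmatively for $n=2$
(Corollary \ref{russell}) and removes perfectness from the above characterization (Corollary
\ref{char}). Next, over every imperfect field, we show that separability cannot be omitted (Theorem
\ref{insep}). Finally, we answer Question 1(a) negatively for every $n\ge2$ and every imperfect field
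(Theorem \ref{rational}). We do not consider Question 1(b) for $n\ge3$.

We use log del Pezzo surfaces of rank one in the manner of \cite{MT} and \cite{KM}. The new
difficulty is that such a surface may have singular points with inseparable residue fields. These
points give rise to three families of hypersurfaces in characteristics two and three, which we
determine (Proposition \ref{equations}) and then exclude by a degree estimate of Mason--Stothers type.

\section{Log surfaces}

This section collects the results that we shall quote. Degrees and intersection numbers are taken
over $k$; thus $\deg P=[k(P):k]$ for a closed point $P$. Normal crossings are understood in the sense
of regular schemes. We shall use that a regular point with residue field $k$ is smooth, and that a
variety is smooth along any smooth Cartier divisor.

We begin with two theorems on the plane, due to Kambayashi (\cite{Ka}) and Miyanishi (\cite{Mi})
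respectively.

\begin{thm}\label{plane}
\begin{enumerate}
\item[\rm(i)] If a $k$-algebra $A$ becomes a polynomial ring in two variables over a separable
algebraic extension of $k$, then $A\cong k^{[2]}$.
\item[\rm(ii)] For any non-trivial $\mathbb G_a$-action on $\kb^{[2]}$, there are variables $u,v$ of
$\kb^{[2]}$ such that the ring of invariants is $\kb[u]$.
\end{enumerate}
\end{thm}

The minimal model program for surfaces is available over every field (\cite[Theorem 1.1]{T}). We
need the following case.

\begin{thm}\label{mmp}
Let $S$ be a regular projective surface over $k$ and $B$ a reduced simple normal crossings divisor
such that $K_S+B$ is not pseudo-effective. Then successive contractions of irreducible curves of
negative self-intersection lead to a $\bQ$-factorial dlt pair $(W,\Delta)$, where $\Delta$ is the
push-forward of $B$, such that one of the following holds:
\begin{enumerate}
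\item[\rm(i)] There is a morphism $\varphi$ from $W$ onto a curve $T$ with
$\varphi_*\cO_W=\cO_T$ such that $-(K_W+\Delta)$ is $\varphi$-ample.
\item[\rm(ii)] $W$ has Picard number one and $-(K_W+\Delta)$ is ample.
\end{enumerate}
\end{thm}

The local structure of such pairs is known for arbitrary residue fields (cf.\
\cite[2.31, 3.35, 3.36]{Ko}).

\begin{lem}\label{dlt}
Let $(W,\Delta)$ be a dlt surface pair with $\Delta$ reduced, and let $\pi:Y\to W$ be the minimal
resolution. Then the components of $\Delta$ are regular, and $\Delta$ has simple normal crossings at
the regular points of $W$. If $P\in\Delta$ is a singular point of $W$, then:
\begin{enumerate}
\item[\rm(i)] $P$ lies on only one component of $\Delta$. Its strict transform and the exceptional
curves $E_1,\dots,E_l$ over $P$ form, in this order, a chain with transversal $k(P)$-rational nodes.
Moreover $E_j\cong\bP^1_{k(P)}$ and $E_j^2=-e_j\deg P$ with $e_j\ge2$.
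\item[\rm(ii)] Write the continued fraction $e_1-1/(e_2-\cdots-1/e_l)$ as $m_P/q_P$ in lowest terms,
so that $0<q_P<m_P$, and $q_P=1$ only if $l=1$. Then $E_1$ has coefficient $q_P/m_P$ in
$\pi^*\Delta$.
\item[\rm(iii)] In $\pi^*(K_W+\Delta)-K_Y$, every $E_j$ has coefficient in $[0,1)$, and $E_1$ has
coefficient $1-1/m_P$.
\end{enumerate}
Consequently, for a component $\Delta_0$ of $\Delta$,
\begin{equation}\label{adj}
(K_W+\Delta)\cdot\Delta_0=\deg K_{\Delta_0}+(\Delta-\Delta_0)\cdot\Delta_0
+\sum_{P}\Big(1-\frac1{m_P}\Big)\deg P,
\end{equation}
where $P$ runs over the singular points of $W$ on $\Delta_0$.
\end{lem}

We shall also need relative vanishing (\cite[Theorem 10.4]{Ko}) and a property of rational
singularities (\cite[Theorem 12.1]{L}).

\begin{lem}\label{van}
Let $\pi:Y\to W$ be a resolution of a normal surface and $L$ a divisor on $Y$.
\begin{enumerate}
\item[\rm(i)] If $L-K_Y$ is $\pi$-numerically equivalent to an exceptional $\bQ$-divisor with
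coefficients in $[0,1)$, then $R^1\pi_*\cO_Y(L)=0$.
\item[\rm(ii)] If $R^1\pi_*\cO_Y=0$ and $L$ has degree zero on every exceptional curve over a point
$P$, then $\pi_*L$ is Cartier at $P$.
\end{enumerate}
\end{lem}

By a {\it cylinder} we mean a variety $T\times\A^1$, where $T$ is an affine curve. The next lemma is
a standard application of elementary transformations (cf.\ \cite{G}). We include the proof, as it has
to be carried out over $k$.

\begin{lem}\label{chain}
Let $Y$ be a smooth, projective, geometrically rational surface over $k$. Let $B\subset Y$ be a chain
of copies of $\bP^1_k$ with transversal $k$-rational nodes. If $Y\setminus B$ is affine and $B$
supports a divisor of positive self-intersection, then $Y\setminus B$ contains an open cylinder.
\end{lem}

\begin{proof}
We modify $(Y,B)$ without changing $Y\setminus B$. Contract $(-1)$-curves of $B$ as long as possible.
Since $B$ is not negative definite, some component $C$ now satisfies $C^2\ge0$.

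Suppose that $C$ has neighbours on both sides. Blowing up its right-hand node repeatedly, we make
$C^2=0$. Blowing up one node of $C$ and contracting $C$ replaces $C$ by another $0$-curve, lowers the
self-intersection of one neighbour by one and raises that of the other by one. So we can make the
left-hand neighbour a $(-1)$-curve and contract it. This shortens the part of $B$ to the left of $C$
and keeps $C^2\ge0$. By induction, we may assume that $C$ is an end of $B$. After further blow-ups at
rational points of $C$, we have $C^2=0$ and $C\cdot B\le1$.

As $H^1(Y,\cO_Y)=0$, the system $|C|$ is a pencil without base points. Its generic member has
arithmetic genus zero, and it meets $B$ because $Y\setminus B$ is affine. Thus it meets $B$ in a
single rational point, and the generic fibre of $Y\setminus B\to\bP^1$ is an affine line.
\end{proof}

\section{Main Theorems}

We first record two elementary results. In the second, $\deg$ denotes the total degree.

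\begin{lem}\label{nonufd}
Let $R=\kb[\xi,\zeta,w]/(h(\xi)w-F(\xi,\zeta))$ with $h\ne0$. If $h$ has a root $\lambda$ such that
$\deg F(\lambda,\zeta)\ge2$, then $R\ncong\kb^{[2]}$.
\end{lem}

\begin{proof}
Suppose that $R\cong\kb^{[2]}$. Then $R\subset\kb(\xi)[\zeta]$, and $R\cap\kb(\xi)=\kb[\xi]$ because
the units of $R$ are constant. Hence $\xi-\lambda$ is irreducible in $R$. But
$R/(\xi-\lambda)=\kb[\zeta,w]/(F(\lambda,\zeta))$ is not a domain, although $R$ is a UFD.
\end{proof}

\begin{lem}\label{degree}
Let ${\rm ch.}\,k=p>0$, $a\in k\setminus k^p$ and $u,v,w\in k[x_1,\dots,x_n]$.
\begin{enumerate}
\item[\rm(i)] $\deg(v^p+aw^p)=p\max\{\deg v,\deg w\}$.
\item[\rm(ii)] Suppose that
\begin{equation}\label{shape}
\Phi(v,w)+\ell(v,w)=g(u),
\end{equation}
where $\ell$ is a non-zero linear form, $g$ is a polynomial whose degree $m\ge2$ is prime to $p$, and
either $\Phi=v^p+aw^p$, or $p=2$ and $\Phi=v^2+aw^4+cw^2$ with $c\in k$. Then the Jacobian matrix of
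$u,v,w$ has rank at most one.
\end{enumerate}
\end{lem}

\begin{proof}
(i) If the leading forms cancelled, then $a$ would be a $p$-th power in $k(x_1,\dots,x_n)$, and hence
in $k$.

(ii) Suppose that the rank is at least two. Then $N:=\max\{\deg v,\deg w\}$ is positive. By (i),
$\deg\Phi(v,w)\ge pN$, so that $m\deg u\ge pN$. Differentiating (\ref{shape}), we get
$d\,\ell(v,w)=g'(u)\,du$. If $du=0$, then also $d\,\ell(v,w)=0$ and the rank is at most one. So
$\partial u\ne0$ for some partial derivative $\partial$. As $\deg g'=m-1$, we obtain
$$
N>\deg\partial\,\ell(v,w)\ge(m-1)\deg u\ge\frac{(m-1)p}{m}\,N\ge N,
$$
a contradiction.
\end{proof}

In Sections \ref{completion} and \ref{graded}, $k$ is a separably closed field of characteristic
$p>0$, and $A$ is a form of $k^{[2]}$ which is separably contained in $k[x_1,\dots,x_n]$. Put
$X=\Spec A$. By descent, $X$ is a smooth, geometrically integral affine surface. The separability
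assumption means that the Jacobian matrix of a set of generators of $A$ has rank two.

Note that {\it every prime divisor of $X$ has a principal multiple}. Indeed, it has an equation over
a finite purely inseparable extension of $k$, and a suitable $p$-power of this equation lies in $A$.

\subsection{A completion of $X$}\label{completion}

\begin{lem}\label{cyl}
If $X$ contains an open cylinder, then $A\cong k^{[2]}$.
\end{lem}

\begin{proof}
The complement of the cylinder is a divisor, so $A[1/f]=R[w]=R^{[1]}$ for some $f\in A$ and some
subring $R$. Being a unit, $f$ lies in $R$. For large $N$, the $\mathbb G_a$-action
$w\mapsto w+f^Nt$ over $R$ preserves $A$. Its ring of invariants is $A_0=A\cap R$, and $R=A_0[1/f]$.
By Theorem \ref{plane}(ii),
$$
A\otimes_k\kb=\kb[u,v]\quad\text{and}\quad A_0\otimes_k\kb=\kb[u].
$$
Consider the $k$-space of elements of $A_0$ whose degree in $x_1,\dots,x_n$ is at most $\deg u$. Over
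$\kb$ it has the basis $1,u$. Hence we may assume that $u\in A_0$ and $A_0=k[u]$.

Now $\kb(u)[v]=\kb(u)[w]$, so $v$ has degree one in $w$. Let $A_1$ be the set of elements of $A$ of
degree at most one in $w$. Then $A_1\otimes_k\kb=\kb[u]\oplus\kb[u]v$. Therefore $A_1/A_0$ is a free
$k[u]$-module of rank one. If $v'\in A_1$ lifts a generator, then $\kb[u,v']=\kb[u,v]$, whence
$A=k[u,v']$.
\end{proof}

By resolution of excellent surfaces, $X=S\setminus B$, where $S$ is a regular projective surface and
$B$ is a reduced simple normal crossings divisor which is the support of an effective ample divisor.

\begin{lem}\label{neg}
$K_S+B$ is not pseudo-effective, and $B$ has a $k$-rational point.
\end{lem}

\begin{proof}
The dominant morphism $\A^n\to X$ extends to a morphism $f:U\to S$, where $\bP^n\setminus U$ has
codimension at least two. Let $H$ be the hyperplane at infinity. Since $k$ is infinite, there is a
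line $L\subset U$ defined over $k$ and not contained in $H$, at whose generic point $df$ has rank two.
The function $M\mapsto\deg(f^*M|_L)$ is non-negative on effective divisors $M$, because $f^*M$
extends to an effective divisor on $\bP^n$. So it is non-negative on pseudo-effective classes.

The point $f(L\cap H)$ is $k$-rational, and the rest of $L$ is mapped into $X$. Hence, along $f(L)$,
the surface $S$ is smooth and the components of $B$ are smooth and transversal. Pulling back
logarithmic $2$-forms, we get a non-zero map
$$
f^*\cO_S(K_S+B)|_L\longrightarrow\Omega^2_{\bP^n}(\log H)|_L\cong\cO_L(-2)^{\oplus\binom n2}.
$$
Thus $\deg f^*(K_S+B)|_L\le-2$, which proves the first assertion. It also shows that $f(L)$ is a
complete curve. As $X$ is affine, $f(L\cap H)\in B$.
\end{proof}

Let $(W,\Delta)$ be the pair obtained from $(S,B)$ by Theorem \ref{mmp}. At each step the boundary
is the support of an effective ample divisor, since ampleness is preserved by push-forward. A
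contracted curve has negative self-intersection, so it meets a boundary component other than itself.
Hence its image lies on the new boundary. It follows that $W\setminus\Delta$ is an affine open subset
of $X$ and that $B$ is mapped into $\Delta$. In particular, all singular points of $W$ lie on $\Delta$,
and $\Delta$ has a $k$-rational point. Let $\pi:Y\to W$ be the minimal resolution.

\begin{prop}\label{reduction}
Either $A\cong k^{[2]}$, or the following hold:
\begin{enumerate}
\item[\rm(i)] $\Delta\cong\bP^1_k$ and $X=W\setminus\Delta$.
\item[\rm(ii)] $\Delta$ and $-(K_W+\Delta)$ are ample.
\item[\rm(iii)] $\sum_P(1-1/m_P)\deg P<2$, where $P$ runs over the singular points of $W$.
\end{enumerate}
\end{prop}

\begin{proof}
In case (i) of Theorem \ref{mmp}, let $F$ be the generic fibre of $\varphi$. Then
$\deg K_F+\deg\Delta|_F<0$, and $\deg\Delta|_F>0$ because $W\setminus\Delta$ is affine. Hence $F$ has
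arithmetic genus zero and $\deg\Delta|_F=1$. So $F\setminus\Delta$ is an affine line, and
$A\cong k^{[2]}$ by Lemma \ref{cyl}.

Assume now that we are in case (ii), and let $\Delta_0$ be a component of $\Delta$ with a rational
point. The right-hand side of (\ref{adj}) is negative, so $\Delta_0\cong\bP^1_k$ and
\begin{equation}\label{bound}
(\Delta-\Delta_0)\cdot\Delta_0+\sum_{P\in\Delta_0}\Big(1-\frac1{m_P}\Big)\deg P<2.
\end{equation}
Suppose that $\Delta$ is reducible. Any two curves on $W$ meet, so by (\ref{bound}) there is exactly
one other component $\Delta_1$, and it meets $\Delta_0$ in a single rational point. Thus
(\ref{bound}) holds for $\Delta_1\cong\bP^1_k$ as well. It shows that each $\Delta_i$ carries at most
one singular point of $W$, and that such a point is rational. By Lemma \ref{dlt}, $\pi^{-1}(\Delta)$
is a chain of copies of $\bP^1_k$ with rational nodes, and so $Y$ is smooth. Lemmas \ref{chain} and
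\ref{cyl} give $A\cong k^{[2]}$.

If $\Delta$ is irreducible, it only remains to prove that $X=W\setminus\Delta$. Otherwise the
complement of $W\setminus\Delta$ in $X$ contains a prime divisor, and a principal multiple of it
gives a non-constant unit on $W\setminus\Delta$. This is impossible, as no non-zero multiple of
$\Delta$ is principal.
\end{proof}

\subsection{The graded ring of $A$}\label{graded}

In this subsection we assume (i)--(iii) of Proposition \ref{reduction}. Let $P_1,\dots,P_r$ be the
singular points of $W$, and set
$$
d_i=\deg P_i,\quad m_i=m_{P_i},\quad q_i=q_{P_i},\quad M=m_1\cdots m_r.
$$
Each $d_i$ is a power of $p$. Let $C\subset Y$ be the strict transform of $\Delta$, which we identify
with $\Delta$. By Lemma \ref{dlt}(ii),
\begin{equation}\label{square}
\Delta^2=C^2+\sum_i\frac{d_iq_i}{m_i}.
\end{equation}

\begin{lem}\label{unimodular}
$H^1(W,\cO_W)=0$, the integers $m_i$ are pairwise coprime, and $\Delta^2=1/M$. Moreover, $d_i$ is
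prime to $m_i$ for each $i$.
\end{lem}

\begin{proof}
The surface $W$ is Cohen--Macaulay and smooth away from the $P_i$, so $W_{\kb}$ is normal. There is
exactly one point of $W_{\kb}$ over each $P_i$. Let $\rho:Z\to W_{\kb}$ be a resolution which is an
isomorphism away from these points. As $Z$ is rational, $H^1(Z,\cO_Z)=0$. As $-K_W$ is ample,
$H^2(W,\cO_W)=0$. The Leray spectral sequence now gives $H^1(W,\cO_W)=0$ and $R^1\rho_*\cO_Z=0$.

Since $X_{\kb}\cong\A^2$, the strict transform of $\Delta_{\kb}$ and the $\rho$-exceptional curves
form a basis of the unimodular lattice $\Pic Z$. Let $n_i$ be the absolute value of the determinant
of the intersection matrix of the exceptional curves over $P_i$. Replacing the first basis vector by
$\rho^*\Delta_{\kb}$, which is orthogonal to the others, we find that
$$
\Delta^2\cdot n_1\cdots n_r=1.
$$
By Cramer's rule, $n_i\rho^*\Delta_{\kb}$ has integral coefficients over $P_i$. By Lemma
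\ref{van}(ii) and faithfully flat descent, $n_i\Delta$ is Cartier at $P_i$. Hence $m_i$ divides $n_i$,
by Lemma \ref{dlt}(ii).

Let $M'={\rm lcm}(m_1,\dots,m_r)$. By (\ref{square}), $M'\Delta^2$ is a positive integer. Therefore
$M'\ge n_1\cdots n_r\ge M\ge M'$, and equality holds throughout. Finally, multiplying (\ref{square})
by $M$ and reducing modulo $m_i$, we see that $d_i$ is a unit modulo $m_i$.
\end{proof}

We filter $A$ by the subspaces $A_j=H^0(W,\cO_W(j\Delta))$ for $j\ge0$, put $A_{-1}=0$, and write
$\gr(A)=\bigoplus_{j\ge0}A_j/A_{j-1}$. We describe this ring through a $\bQ$-divisor, following
Demazure (\cite{D}). The resulting presentation is of the type found by Mori (\cite{Mo}) for graded
factorial domains.

\begin{lem}\label{gr}
There is an isomorphism of graded rings
$$
\gr(A)\cong\frac{k[s_0,s_1,y_1,\dots,y_r]}{(y_1^{m_1}-f_1(s_0,s_1),\dots,y_r^{m_r}-f_r(s_0,s_1))},
$$
where $s_0,s_1$ have weight $M$, $y_i$ has weight $d_iM/m_i$, and $f_i$ is a binary form of degree
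$d_i$ defining $P_i\in\Delta\cong\bP^1_k$.
\end{lem}

\begin{proof}
Choose a rational function $\tau$ with a simple pole along $\Delta$, and set
$\Theta=(\pi^*\Delta+\dv\tau)|_C$. This $\bQ$-divisor has degree $1/M$ and fractional part
$\sum(q_i/m_i)P_i$. The maps $f\mapsto(f\tau^{-j})|_C$ define an injective homomorphism
$$
\gr(A)\longrightarrow G:=\bigoplus_{j\ge0}H^0(C,\lfloor j\Theta\rfloor).
$$

We show that it is surjective. Write $\pi^*(K_W+\Delta)=K_Y+C+E$ and put
$L_j=\lceil j\pi^*\Delta-E\rceil$. By Lemma \ref{dlt}(iii), $L_j\ge\lfloor j\pi^*\Delta\rfloor$, and
the two divisors agree along $C$ and along the exceptional curves which meet $C$. Hence
$$
\pi_*\cO_Y(L_j)=\cO_W(j\Delta),\quad \pi_*\cO_Y(L_j-C)=\cO_W((j-1)\Delta),
$$
and $\cO_Y(L_j)|_C\cong\cO_C(\lfloor j\Theta\rfloor)$. The divisor $L_j-C-K_Y$ is $\pi$-numerically
equivalent to $L_j-(j\pi^*\Delta-E)$, which is exceptional with coefficients in $[0,1)$. So Lemma
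\ref{van}(i) gives an exact sequence
$$
0\to\cO_W((j-1)\Delta)\to\cO_W(j\Delta)\to\cO_C(\lfloor j\Theta\rfloor)\to0.
$$
For $j\ge0$, Proposition \ref{reduction}(iii) gives
$\deg\lfloor j\Theta\rfloor\ge-\sum d_i(1-1/m_i)>-2$, so the last sheaf has no $H^1$. Starting from
$H^1(W,\cO_W)=0$, we get $H^1(W,\cO_W(j\Delta))=0$ for all $j\ge0$. Thus $\gr(A)=G$.

Consider the $\bQ$-divisors on $C$ whose coefficient lies in $\frac1{m_i}\bZ$ at $P_i$ and in $\bZ$
elsewhere. Let $\Lambda$ be the group of their classes modulo principal divisors. The subgroup
$\Pic C=\bZ$ has index $M$ in $\Lambda$, and $\deg\Theta=1/M$. So the degree identifies $\Lambda$
with $\frac1M\bZ$. Up to scalars, the non-zero elements $g\in G_j$ therefore correspond, by
$g\mapsto\dv g+j\Theta$, to all the effective divisors of this kind of degree $j/M$.

Let $s_0,s_1$ be a basis of $G_M$, and let $y_i$ correspond to $P_i/m_i$. The binary forms in
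$s_0,s_1$ correspond to the effective integral divisors. In particular, $y_i^{m_i}=f_i(s_0,s_1)$. Each
effective divisor is uniquely the sum of an effective integral divisor and a divisor
$\sum(e_i/m_i)P_i$ with $0\le e_i<m_i$, and the $e_i$ depend only on its class. Hence the monomials
$y_1^{e_1}\cdots y_r^{e_r}$ with $0\le e_i<m_i$ form a basis of $G$ over $k[s_0,s_1]$.
\end{proof}

\begin{prop}\label{equations}
Either $A\cong k^{[2]}$, or $p\in\{2,3\}$ and $A$ is generated by three elements $u,v,w$ satisfying
an equation of the form (\ref{shape}).
\end{prop}

\begin{proof}
We have $\sum d_i(1-1/m_i)<2$, where the $m_i\ge2$ are pairwise coprime and $\gcd(d_i,m_i)=1$. If
every $d_i$ is $1$, then either $r\le2$, or $r=3$ and the $m_i$ are $2,3,5$. Otherwise, say, $d_1>1$,
and then $d_1=p\le3$. If $d_1=3$, then $m_1=2$ and $r=1$. If $d_1=2$, then $m_1$ is odd, and either
$r=1$, or $r=2$ and $(m_1,m_2,d_2)=(3,2,1)$. This gives the five cases below.

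In any coordinates on $\bP^1_k$, a point of degree $p$ is defined by $s_0^p+as_1^p$ for some
$a\in k\setminus k^p$. We write $\alpha=a^{1/p}\in\kb$. The scalar factor in $f_1$ can be absorbed in
$y_1$ when $m_1$ is prime to $p$. We also use that if $\gr(A)$ is a hypersurface $F_0=0$, then lifts
of its generators present $A$ as a hypersurface $F_0+(\text{terms of lower weight})=0$.

\smallskip
\noindent
{\it Case 1: all $d_i=1$ and $r\le2$.}
We can include the $f_i$ in a basis of $G_M$. Then $\gr(A)$, and hence $A$, is generated by two
elements. Thus $A\cong k^{[2]}$.

\smallskip
\noindent
{\it Case 2: all $d_i=1$ and $(m_1,m_2,m_3)=(2,3,5)$.}
By (\ref{square}), $30C^2+15q_1+10q_2+6q_3=1$. Hence $q_1=q_2=q_3=1$ and $C^2=-1$. So $Y$ is smooth,
and $Y\setminus X$ consists of $C$ and three disjoint curves $E_1,E_2,E_3\cong\bP^1_k$, each meeting
$C$ once, with $E_i^2=-m_i$. These four curves form a basis of $\Pic Y_{\kb}$. By adjunction,
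$K_Y=-2C-E_1-E_2-E_3$, so $K_Y^2=-2$. But a smooth rational surface of Picard number four has $K^2=6$.
Hence this case does not occur.

\smallskip
\noindent
{\it Case 3: $p=3$, $r=1$ and $(d_1,m_1)=(3,2)$.}
Here $\gr(A)$ is given by $u^2=v^3+aw^3$, where $u,v,w$ have weights $3,2,2$. After completing the
square, $A$ is given by
$$
u^2=v^3+aw^3+Q(v,w)+\ell(v,w)+c_0,
$$
with $Q$ a quadratic form, $\ell$ a linear form and $c_0\in k$. Over $\kb$, put $V=v+\alpha w$ and
write $Q=\beta_0w^2+\beta_1Vw+\beta_2V^2$ and $\ell=l_0w+l_1V$. With $U=u-\lambda w$, where
$\lambda^2=\beta_0$, the equation becomes
$$
(2\lambda U-\beta_1V-l_0)\,w=V^3+\beta_2V^2+l_1V+c_0-U^2.
$$
Let $\xi$ be the coefficient of $w$. If $\lambda\ne0$, Lemma \ref{nonufd} applies with $\zeta=V$. If
$\lambda=0$ and $\beta_1\ne0$, it applies with $\zeta=U$. As $A$ is a form of $k^{[2]}$, we conclude
that $\beta_0=\beta_1=0$, i.e., $Q=\beta_2(v+\alpha w)^2$. Then $\beta_2$ and $2\alpha\beta_2$ lie in
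$k$, so $Q=0$. The equation is therefore $v^3+aw^3+\ell(v,w)=u^2-c_0$.

\smallskip
\noindent
{\it Case 4: $p=2$, $r=1$, $d_1=2$, and $m=m_1\ge3$ is odd.}
Here $\gr(A)$ is given by $v^2+aw^2=u^m$, where $u,v,w$ have weights $2,m,m$. Hence $A$ is given by
$$
v^2+aw^2+b(u)v+c(u)w=g(u),\qquad\deg g=m.
$$
With $V=v+\alpha w$, this reads $(c(u)+\alpha b(u))\,w=V^2+b(u)V+g(u)$. By Lemma \ref{nonufd},
$c+\alpha b$ is constant. As $\alpha\notin k$, both $b$ and $c$ are constant.

\smallskip
\noindent
{\it Case 5: $p=2$, $r=2$, $(d_1,m_1)=(2,3)$ and $(d_2,m_2)=(1,2)$.}
Taking $s_1=f_2$, we see that $\gr(A)$ is given by $v^2+aw^4=u^3$, where $u,v,w$ have weights
$4,6,3$. Listing the monomials of weight less than $12$, we find that $A$ is given by
$$
v^2+aw^4+bv=f(u,w),\qquad b=b_0+b_1w+b_2u,
$$
where $f\in k[u,w]$ has total degree three and is monic of degree three in $u$. With
$V=v+\alpha w^2$, this reads
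$$
V^2+bV=\tilde f(u,w),\qquad\tilde f=f+\alpha w^2b.
$$
Let $\tilde f_3$ be the cubic part of $\tilde f$. Suppose that it has three distinct linear factors,
and consider the closure of $X_{\kb}$ in $\bP^3$ with respect to $u,w,V$. Its section at infinity
consists of three lines meeting at the point $u=w=0$. The closure is smooth at this point because of
the term $V^2$, and it is smooth at the other points at infinity because the section is smooth there.
So it is a smooth cubic surface, of Picard number seven. But its Picard group is generated by the
three lines, a contradiction.

Hence $\tilde f_3=U^2(U+\gamma w)$, where $U=u+\beta w$ and $\beta,\gamma\in\kb$. Write
$b=b_0+b_2U+b'w$ and
$$
\tilde f=\tilde g(U)+\gamma U^2w+e_0w^2+e_1Uw+e_2w,
$$
with $\tilde g$ a monic cubic. Choose $\lambda$ with $\lambda^2+\lambda b'=e_0$, and put
$V_1=V+\lambda w$. The equation becomes
$$
\big(b'V_1+\gamma U^2+(e_1+\lambda b_2)U+e_2+\lambda b_0\big)\,w=V_1^2+(b_0+b_2U)V_1+\tilde g(U).
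$$
Let $\xi$ be the coefficient of $w$. If $b'\ne0$, then $\xi,U$ are variables of $\kb[U,V_1]$. On
$\xi=0$, the right-hand side has degree four in $U$ if $\gamma\ne0$, and degree three if $\gamma=0$.
This contradicts Lemma \ref{nonufd}. So $b'=0$, and the same lemma, with $\zeta=V_1$, gives
$\gamma=e_1+\lambda b_2=0$.

Now $\tilde f_3=u^3+\beta u^2w+\beta^2uw^2+\beta^3w^3$. The coefficient of $u^2w$ is the same in $f$
and $\tilde f$, so $\beta\in k$. Comparing the coefficients of $uw^2$ and $w^3$, we get
$\alpha b_2,\alpha b_1\in k$. Thus $b_1=b_2=0$, and so $e_1=0$. Replacing $u$ by $U\in A$, we bring
the equation of $A$ to the form
$$
v^2+aw^4+cw^2+b_0v+c'w=g(u),\qquad c,c'\in k,\quad\deg g=3.
$$

\smallskip
In each of Cases 3--5, $A$ is now the hypersurface $\Phi(v,w)+\ell(v,w)=g(u)$, with $\Phi$ and $g$ as
in Lemma \ref{degree} and $\ell$ a linear form. If $\ell$ were zero, this hypersurface would be
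singular at its geometric points with $g'(u)=0$. Such points exist, since $\deg g'\ge1$. Hence
$\ell\ne0$.
\end{proof}

\subsection{Triviality of forms}

From now on, $k$ is an arbitrary field.

\begin{thm}\label{main}
Let $A$ be a form of $k^{[2]}$. If $A$ is separably contained in $k^{[n]}$ for some $n$, then
$A\cong k^{[2]}$.
\end{thm}

\begin{proof}
The hypotheses are preserved by extension of $k$. By Theorem \ref{plane}(i), we may assume that $k$
is separably closed, and then that ${\rm ch.}\,k>0$. Suppose that $A\ncong k^{[2]}$. By Propositions
\ref{reduction} and \ref{equations}, $A$ has generators $u,v,w$ satisfying (\ref{shape}). By Lemma
\ref{degree}(ii), their Jacobian matrix has rank at most one. This contradicts separability.
\end{proof}

As a birational extension is separable, we obtain the answer to Question 1(b) for $n=2$.

\begin{cor}\label{russell}
A purely inseparable form of $k^{[2]}$ which is birationally contained in $k^{[2]}$ is trivial.
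\end{cor}

\begin{cor}\label{char}
Let $A$ be a finitely generated $k$-algebra of dimension two which is separably contained in
$k^{[n]}$. If $A\otimes_k\kb$ is a regular UFD, then $A\cong k^{[2]}$.
\end{cor}

\begin{proof}
By the theorem of Fujita, Miyanishi, Sugie and Russell recalled in the Introduction (see \cite{R2}),
applied over $\kb$, the ring $A$ is a form of $k^{[2]}$. Now apply Theorem \ref{main}.
\end{proof}

\begin{rem}
{\em
If $A^{[m]}\cong k^{[m+2]}$, then $A$ satisfies the hypotheses of Corollary \ref{char}. So the
corollary contains the cancellation theorem of \cite{BG}.
}
\end{rem}

\subsection{Two non-trivial forms}

Let $k$ be an imperfect field of characteristic $p$. Fix $a\in k\setminus k^p$ and put
$\alpha=a^{1/p}$. We first show that Theorem \ref{main} fails without separability, even for finite
extensions.

\begin{thm}\label{insep}
The ring $A=k[u,v,w]/(v^p+aw^p+w-u^{p+1})$ is a non-trivial purely inseparable form of $k^{[2]}$.
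There is an embedding $A\subset k^{[2]}$ such that $k^{[2]}$ is a finite $A$-module.
\end{thm}

\begin{proof}
Over $k(\alpha)$ we have $w=u^{p+1}-(v+\alpha w)^p$, so $A\otimes_kk(\alpha)$ is the polynomial ring
in $u$ and $v+\alpha w$. If $A$ were $k^{[2]}$, then the Jacobian matrix of $u,v,w$ would have rank
two, contrary to Lemma \ref{degree}(ii).

In $k[x,y]$, set
$$
t=x+y^p+ax^p+a^{p+2},\quad \tilde u=t^p+a^{p+1},\quad \tilde v=t\tilde u+y,\quad
\tilde w=a\tilde u+x-t.
$$
Then
$$
\tilde v^p+a\tilde w^p+\tilde w=\tilde u^{p+1}+(x+y^p+ax^p-t)+a(\tilde u-t^p)=\tilde u^{p+1}.
$$
So $u,v,w\mapsto\tilde u,\tilde v,\tilde w$ defines a homomorphism $A\to k[x,y]$. The element $t$ is
integral over its image, and hence so are $y=\tilde v-t\tilde u$ and $x=\tilde w-a\tilde u+t$. The
homomorphism is therefore finite. Since $A$ is a domain of dimension two, it is injective.
\end{proof}

We now answer Question 1(a). The surface below is the affine modification of the plane with divisor
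$x^p+ay^p+y=0$, a non-trivial form of the line, and with centre the origin. Modifications of this kind
were used over $\mathbb C$ by tom Dieck and Petrie (\cite{DP}) to construct contractible surfaces.

\begin{thm}\label{rational}
Let $A=k[u,v,z]/(z^{p-1}(u^p+av^p)+v-1)$. For every $n\ge2$, the ring $A^{[n-2]}$ is a non-trivial
purely inseparable form of $k^{[n]}$ whose field of fractions is purely transcendental over $k$.
\end{thm}

\begin{proof}
Over $k(\alpha)$ we have $v=1-z^{p-1}(u+\alpha v)^p$, so $A\otimes_kk(\alpha)$ is the polynomial ring
in $z$ and $u+\alpha v$. The elements $x=zu$ and $y=zv$ satisfy $x^p+ay^p+y=z$. Hence the field of
fractions of $A$ is $k(x,y)$.

Suppose that $A^{[n-2]}\cong k^{[n]}$. Then $u,v,z$ are polynomials, $z\ne0$, and
$N=\max\{\deg u,\deg v\}$ is positive. By Lemma \ref{degree}(i),
$$
N\ge\deg(1-v)=\deg\big(z^{p-1}(u^p+av^p)\big)\ge pN,
$$
a contradiction.
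\end{proof}

\end{document}
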